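\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\T}{\mathbb T}\newcommand{\La}{\Lambda}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}\newcommand{\sT}{\mathsf T}\newcommand{\uhom}{\mathcal Hom}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
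\DeclareMathOperator{\Wr}{Wr}\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spn}{span}\DeclareMathOperator*{\colim}{colim}

\title[Variation of Skeletons and Locally Toric Flips]{Variation of Lagrangian Skeletons and the Bondal--Orlov--Kawamata Conjecture for Toric Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a flip of orbifolds which is toric \'etale locally on the base induces an embedding of derived categories, and that such a flop induces an equivalence. There is no condition on the dimension, on the local Picard number, or on the monodromy of the singular strata. In particular, all projective crepant resolutions of a variety with toric singularities are derived equivalent, and the derived McKay correspondence holds for all abelian quotient singularities, globally. The main idea is to move one mirror skeleton to the other by a Hamiltonian flow, without splitting the flip into elementary wall crossings.
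\end{abstract}
\maketitle

\section*{Introduction}

\subsection{Flips with Monodromy}
A toric flip can be cut into elementary steps. One joins two polarizations by a generic line in the secondary fan, and each wall on the line is a variation of GIT for $\C^*$. Zhou \cite{Zh} showed how one such step appears on the mirror side, as a variation of Lagrangian skeletons in $T^*\T^n$.

The need for a generic line is an obstacle when the flip is only locally toric. The monodromy of a singular stratum acts on the local secondary fan, and global polarizations lie in the invariant part. A line of invariant polarizations may pass through cones of any codimension. Perturbing the line gives a local functor, but this functor has no reason to be monodromy invariant, so it cannot be glued. In this paper we cross such cones directly, with a variation of skeletons that keeps all the symmetry.

\subsection{Setup and Results}
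We work over $\C$, and $\Coh$ denotes the bounded derived category of coherent sheaves. Let $Z$ be a normal variety, or a normal connected separated Deligne--Mumford (DM) stack of finite type. Consider proper birational morphisms from smooth DM stacks
\[ X_+\longrightarrow Z\longleftarrow X_- . \]
We call this diagram {\bf locally toric} if the following hold.
\begin{enumerate}
\item $Z$ is covered by \'etale maps $U\to Z$ admitting \'etale maps $\alpha:U\to U_\sigma$ to affine toric varieties, such that $X_\pm|_U$ are the pull-backs of the toric orbifolds $X_{\Sigma_\pm}$ of two simplicial stacky fans with support $\sigma$. We call $\alpha$ a \emph{chart}.
\item Both morphisms are projective. That is, $X_\pm$ carry line bundles $\mathcal L_\pm$ whose powers descend, in each chart, to relatively ample bundles on the coarse spaces.
\end{enumerate}
The charts need not be compatible with each other, and no global boundary divisor is assumed. We write $K_{X_+}\ge K_{X_-}$ if this inequality holds after pull-back to a common resolution.

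\begin{theorem}\label{thm:main}
Let $X_+\to Z\leftarrow X_-$ be locally toric. Assume that $K_{X_-}$ is nef over $Z$ and that $K_{X_+}\ge K_{X_-}$. Then there is a fully faithful $Z$-linear functor
\[ \Coh(X_-)\hookrightarrow\Coh(X_+). \]
If $K_{X_+}=K_{X_-}$, it can be chosen to be an equivalence.
\end{theorem}

The hypotheses on $K$ hold for flips, flops and divisorial contractions. So the conjecture of Bondal--Orlov \cite{BO} and Kawamata \cite{Ka1} is true for all locally toric maps of these kinds. Taking $Z$ to be a quotient stack shows that the functor can be made equivariant for any finite group acting on the diagram.

In the next statement only the singularities of $Z$ are assumed to be toric, meaning that $Z$ is \'etale locally isomorphic to toric varieties.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Let $Z$ be a $\Q$-Gorenstein variety with toric singularities. Any two projective crepant resolutions of $Z$, by varieties or by orbifolds, are derived equivalent.
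\item Let $Z$ have abelian quotient singularities, with canonical orbifold $\mathcal Z$. Let $X\to Z$ be a projective resolution with $K_X$ nef over $Z$. Then $\Coh(X)$ embeds in $\Coh(\mathcal Z)$. If $X$ is crepant, the two are equivalent.
\end{enumerate}
\end{corollary}

We use both projectivity and the nefness of $K_{X_-}$. We do not treat non-projective resolutions, or $K$-inequalities that are not compositions of maps as in Theorem \ref{thm:main}.

\subsection{Related works}
\subsubsection{Flips and derived categories}
Threefold flops were settled in \cite{Br}, and the McKay correspondence in dimension three in \cite{BKR}. The closest result to ours is Kawamata's \cite{Ka2,Ka3}. He treats toroidal maps whose local model is a single circuit, and hence all maps that factor into these. This includes projective toric flips and flops, and abelian quotients of $\C^n$. Window subcategories \cite{BFK,HL} apply when the unstable strata on the two sides match, and \cite{HLS} treats walls of higher codimension when the weights are quasi-symmetric. Example \ref{ex:flop} is an extremal flop that is neither a circuit nor quasi-symmetric. Some hypothesis on a $K$-inequality is necessary, by the counterexamples of \cite{ZZ}.

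\subsubsection{Mirror symmetry}
Variations of skeletons for $\C^*$-actions and for quasi-symmetric actions are constructed in \cite{Zh,HZ}. It is a familiar prediction that paths in the complement of the discriminant give derived equivalences; see \cite{SV} for toric boundaries and \cite{BHH} for surfaces. Mirror symmetry has been applied to symmetries of fans in \cite{GQSX,Fan}. Our cut-off potentials are relatives of the tropical localizations in \cite{Ab,GaS}. Functors obtained from wrapping, from gapped specialization and from Lagrangian cobordisms appear in \cite{Kuo,NS,Li}. Theorem \ref{thm:A} is in the same spirit, and we prove it directly.

\subsection{Sketch of the Proof}
Locally, $X_\pm$ are mirror to skeletons $\La_\pm\subset T^*\T^n$. We build a complex function $W$ on the punctured cotangent bundle. For small covectors the Hamiltonian flow of $-\operatorname{Im}W$ has attractor $\La_-$, and for large covectors it has attractor $\La_+$. In between, $W$ is close to a Laurent polynomial with slowly varying coefficients. The flow carries $\La_-$ outwards until it converges into $\La_+$. Since $\operatorname{Re}W$ increases on the way, the induced functor on sheaves is fully faithful (Section \ref{s:var}).

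The coefficients of $W$ are made from the two polarizations and one path in $\C^2$. The same path works for all charts (Section \ref{s:ham}). The resulting local functors are rigid, which makes them independent of the chart (Section \ref{s:rigid}). They then glue (Section \ref{s:proof}).

\subsection{Notation}
1. $N$ and $M$ are dual lattices of rank $n$, and $\T=M_\R/2\pi M$. A point of $T^*\T=\T\times N_\R$ is $z=(\theta,p)$. For $a\in N$ we put $\theta_a=\langle\theta,a\rangle$, and $\partial_a$ is the derivative in $p$ along $a$. The zero section is $0_\T$.

2. $\sigma\subset N_\R$ is a strictly convex rational cone, of any dimension. We put $Y=\T\times\sigma$ and $Y^\circ=Y\setminus0_\T$.

3. Let $\Sigma$ be a simplicial stacky fan with support $\sigma$. Each $p\in\sigma$ is uniquely $\sum p_aa$, with $p_a\ge0$ supported on the generators of one cone. We put
\[ \psi=\sum p_a,\qquad D=\sum p_a(1-\cos\theta_a),\qquad \La_\Sigma=\{D=0\}\subset Y. \]
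Thus $\psi$ is the log discrepancy function of $X_\Sigma$, and $\La_\Sigma$ is its FLTZ skeleton.

4. The Hamiltonian field $X_g$ is $\dot\theta=\partial g/\partial p$, $\dot p=-\partial g/\partial\theta$. Its flow is $\phi^g_s$. Homogeneous means positively homogeneous of degree one in $p$.

5. $\Hom$ is derived. The letters $b$ and $C$ in inequalities denote positive constants, which may change from line to line.

\section{Examples}

\begin{example}
Take the weights $(3,-1)$ from \cite{Zh}, so $X_+=[\C/\mu_3]$ and $X_-=Z=\C$. The skeletons in $T^*S^1$ have three rays and one ray. The model for $W$ is $x+cx^3$, where $|x|$ increases with $p$. An arc of $\{\operatorname{Im}W=0\}$ joins the ray of $\La_-$ near $x=0$ to a ray of $\La_+$ near $x=\infty$. The functor transports sheaves along this arc.
\end{example}

\begin{example}\label{ex:flop}
Let $(\C^*)^3$ act on $\C^9$ with weights $e_i,e_i,-e_i-e_{i+1}$ for $i\in\Z/3$. The characters $\pm(1,1,1)$ give a flop of six-dimensional Calabi--Yau orbifolds. One side is the total space of
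\[ \cO(-1,-1,0)\oplus\cO(0,-1,-1)\oplus\cO(-1,0,-1)\quad\text{over }(\mathbb P^1)^3, \]
and the other has an orbifold point $[\C^6/\mu_2]$. Multiply by a smooth variety with a free $\Z/3$-action, and divide by the diagonal action. The result is a locally toric flop of relative Picard number one, so it has no factorization over $Z$. Its local Picard number is three, and the weights are not quasi-symmetric.
\end{example}

\begin{example}
Let $H=\mu_d^n\cap SL_n$. Cut the simplex $\{x_i\ge0,\ \sum x_i=d\}$ by the hyperplanes $x_i+\dots+x_j\in\Z$. This gives a projective crepant resolution $X\to\C^n/H$ that is invariant under cyclic permutations. Theorem \ref{thm:main} gives $\Coh([X/(\Z/n)])\simeq\Coh([\C^n/(H\rtimes\Z/n)])$ for all $d$ and $n$.
\end{example}

\section{Background}

\subsection{Sheaves and Hamiltonian Flows}
Let $Sh$ denote the unbounded derived $\infty$-category of sheaves of $\C$-vector spaces. We use the microsupport estimates of \cite[\S5.4, Theorem 6.3.1]{KS}; see \cite{RS} for unbounded complexes. In particular,
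\begin{equation}\label{eq:hom}
SS(\uhom(\cF,\cG))\subset SS(\cG)-SS(\cF)
\end{equation}
whenever the two microsupports meet only in the zero section. For a closed conic set $\Xi$, the category $Sh_\Xi$ of sheaves microsupported in $\Xi$ is closed under limits and colimits \cite{GV}. Our conic sets always contain the zero section.

Let $g$ be a smooth homogeneous Hamiltonian with complete flow on a punctured cotangent bundle. It may depend on time and on parameters. By \cite[Theorem 3.7, Remark 3.9]{GKS}, its flow lifts to autoequivalences of $Sh$, which we also call $\phi^g_s$. The sheaves $\phi^g_sG$ are the slices of one sheaf. The non-zero microsupport of that sheaf consists of the points of $\phi^g_s(SS(G))$, with $ds$-component $-g$.

On $T^*(\T\times\R)$ we use coordinates $(\theta,t;\xi,\tau)$. We write a ray with $\tau>0$ as $(z,t)$, where $z=(\theta,\xi/\tau)$. A Hamiltonian flow on $T^*\T$ lifts to these pairs by
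\begin{equation}\label{eq:lift}
\dot t=g-p\cdot\partial g/\partial p .
\end{equation}
If $g$ has compact support, the lift gives an autoequivalence of $Sh(\T\times\R)$ that preserves compact supports. It commutes with the translation $\sT_d$ in $t$. For $d\ge0$ and sheaves with $\tau\ge0$, it also commutes with the natural map $\cF\to\sT_d\cF$ \cite{GKS,GuS}.

Let $I$ be an open interval. We call $\cG\in Sh(\T\times I)$ a {\bf variation inside $\Xi$} if every point of $SS(\cG)$ has $(\theta,\xi)\in\Xi$, and has $\tau=0$ whenever $\xi=0$. We write $G_t$ for its slices, and $G_{[t,t']}$ for the push-forward to $\T$ of $\cG|_{\T\times[t,t']}$.

\begin{lemma}\label{lm:var}
Consider the restriction maps $G_t\leftarrow G_{[t,t']}\to G_{t'}$.
\begin{enumerate}
\item If $SS(H)\cap\Xi\subset0_\T$, then $\Hom(H,-)$ and $\Hom(-,H)$ send both maps to isomorphisms.
\item If $\tau\le0$ on $SS(\cG)$, the left map is an isomorphism. The resulting continuation maps give $G_{t'}=\colim_{t<t'}G_t$.
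\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:hom}, the push-forwards to $I$ of $\uhom(H\boxtimes\C_I,\cG)$ and $\uhom(\cG,H\boxtimes\C_I)$ are constant. Each cone in (1) is the cohomology of one of them with supports in a half-open interval, so it vanishes. The isomorphism in (2) is the microlocal Morse lemma. Finally $G_{t'}=\colim_{t<t'}G_{[t,t']}$ holds for any sheaf.
\end{proof}

\subsection{Coherent-Constructible Correspondence}
Kuwagaki's theorem \cite{Ku}, for the functor of \cite{FLTZ}, gives
\begin{equation}\label{eq:ccc}
\QCoh(X_\Sigma)\simeq Sh_{\La_\Sigma}(\T).
\end{equation}
We have applied $\theta\mapsto-\theta$ to remove the usual sign from the skeleton. The functor sends a line bundle on an affine chart to the push-forward of the dualizing sheaf of a translated open dual cone. Three properties follow from this definition.
\begin{itemize}
\item It is natural for isomorphisms of stacky fans.
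\item Push-forward from a toric open substack becomes the inclusion of sheaves on the smaller skeleton. The open torus corresponds to local systems.
\item If $m\in M_\Q$ equals $1$ on all generators, then tensoring with $\omega$ becomes translation by $\pm2\pi m$.
\end{itemize}

\section{Variation of Skeletons along a Hamiltonian Flow}\label{s:var}

\subsection{Ends and Wrapping}
Let $\La=\La_\Sigma$, and let $\Wr:Sh(\T)\to Sh_\La(\T)$ be left adjoint to the inclusion.

\begin{definition}\label{d:end}
A {\bf $\Sigma$-end} is a pair $(f,g)$ of smooth homogeneous functions on $T^*\T\setminus0_\T$ such that:
\begin{enumerate}
\item $\partial f/\partial\theta$ and $\partial g/\partial\theta$ lie in $\spn\delta$ on $\T\times\delta$, for each cone $\delta\in\Sigma$;
\item on $Y^\circ$ we have $f\le\psi$, $X_gf\ge\frac34\psi$ and $X_gD\le\frac12D$;
\item on $\La\setminus0_\T$ we have $g=0$ and $f>0$.
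\end{enumerate}
\end{definition}

By (1), both flows preserve the relative interior of each $\T\times\delta$, where $D$ is smooth. Follow an orbit of $X_g$ in $Y^\circ$ on which $f>0$. By (2), $f$ grows at least like $e^{3s/4}$, hence so does $|p|$, while $D$ grows at most like $e^{s/2}$. Since $g$ is conserved,
\begin{equation}\label{eq:decay}
D/|p|=O(e^{-s/4}),\qquad g/|p|=O(e^{-3s/4}).
\end{equation}
Call a closed conic set $\Xi\subset Y$ \emph{positive} if $f,g>0$ on $\Xi\setminus0_\T$. By \eqref{eq:decay}, $\phi^g_s\Xi$ then converges uniformly into $\La$, so the set
\[ \Xi^+=\La\cup\bigcup_{s\ge0}\phi^g_s\Xi \]
is closed. Since $X_fg=-X_gf<0$, the set $\phi^f_{-s}\La$ is positive for all $s>0$. We put $\La^\flat=\phi^f_{-1}\La$, and $F^\flat=\phi^f_{-1}F$ for $F\in Sh_\La$.

\begin{lemma}\label{lm:wrap}
Let $\Xi$ be positive, $G\in Sh_\Xi$ and $F\in Sh_\La$.
\begin{enumerate}
\item $\Wr G=\colim_s\phi^g_sG$, and $\Wr F^\flat=F$.
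\item If $SS(H)\cap\Xi^+\subset0_\T$, then $\Hom(H,G)\to\Hom(H,\Wr G)$ is an isomorphism.
\item $\Wr:Sh_\Xi\to Sh_\La$ preserves limits.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The variation $\phi^g_sG$ has $\tau\le0$ and avoids $\La\setminus0_\T$. Its colimit is microsupported in $\bigcap_s(\phi^g_s\Xi)^+=\La$. By Lemma \ref{lm:var}(1), the colimit has the same maps to $Sh_\La$ as $G$. The same argument applies to $F=\colim_{s<0}\phi^f_sF$.

(2) Reparametrize by $u=s/(1+s)$, to get a variation $\cG$ on $\{u<1\}$. On its microsupport $\tau=-(1+s)^2g$, so $\tau/|\xi|\to0$ as $u\to1$ by \eqref{eq:decay}. Let $j$ be the inclusion of $\{u<1\}$. The slice of $j_*\cG$ at $u=1$ is $E=\colim G_u=\Wr G$. Let $\cG'$ be the pull-back of $j_*\cG$ under $u\mapsto\min(u,1)$. There are triangles
\[ E\boxtimes\C_{(1,\infty)}\to\cG'\to j_*\cG,\qquad j_!\cG\to\cG'\to E\boxtimes\C_{[1,\infty)}. \]
By \cite[Theorem 6.3.1]{KS}, a point of $SS(\cG')$ over $u=1$ has $(\theta,\xi)\in\La$. It has $\tau\le0$ by the first triangle and $\tau\ge0$ by the second. So $\cG'$ is a variation inside $\Xi^+$ from $G$ to $E$, and Lemma \ref{lm:var} applies.

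(3) For large $s$, the set $(\phi^g_s\Xi)^+$ meets $\La^\flat$ only in $0_\T$. Then
\[ \Hom(F,\Wr G)=\Hom(F^\flat,\Wr G)=\Hom(F^\flat,\phi^g_sG), \]
and the last term preserves limits in $G$.
\end{proof}

\subsection{Admissible Pairs}
Let $\Sigma_\pm$ be two fans with support $\sigma$. We use the subscripts $\pm$ for the associated objects.

\begin{definition}
A pair $(f,g)$ of smooth functions on $T^*\T\setminus0_\T$ is {\bf admissible} if:
\begin{enumerate}
\item it equals a $\Sigma_-$-end $(f_-,g_-)$ on an \emph{inner region} $|p|<r_-$, and a $\Sigma_+$-end $(f_+,g_+)$ on an \emph{outer region} $|p|>r_+$;
\item $\partial g/\partial\theta\in\spn\sigma'$ on $\T\times\sigma'$, for each face $\sigma'$ of $\sigma$;
\item $X_gf>0$ on $Y^\circ\cap\{g=0\}$.
\end{enumerate}
A \emph{homotopy} is a smooth family of admissible pairs with common radii $r_\pm$.
\end{definition}

An admissible pair for $\sigma$ is also admissible for each face of $\sigma$.

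\begin{theorem}\label{thm:A}
An admissible pair defines a fully faithful functor
\[ \Phi:Sh_{\La_-}(\T)\to Sh_{\La_+}(\T) \]
that preserves limits and colimits and is the identity on local systems. Up to isomorphism, $\Phi$ depends only on the homotopy class of the pair, is natural under affine automorphisms of $\T$, and restricts to the corresponding functor for each face of $\sigma$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Construction of the Functor}
Write $\phi_s=\phi^g_s$ and $\phi^-_s=\phi^{g_-}_s$. In the descriptions of sets below, both flows are understood to fix $0_\T$. For small $c>0$ we have
\begin{equation}\label{eq:strip}
X_gf\ge b|p|\quad\text{on }Y^\circ\cap\{0\le g\le c\}.
\end{equation}
This follows from homogeneity on the two ends and from compactness between them. For $S>0$ put
\[ \Omega_0=\{z\in\La_-^\flat: g_-(z)\le c\},\qquad \Omega=\bigcup_{0\le s\le S}\phi^-_s\Omega_0 . \]
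These sets are compact and fiberwise star-shaped, and $|p|\le Cc$ on $\Omega_0$.

\begin{lemma}\label{lm:Psi}
Let $c$ be small. There is a compactly supported Hamiltonian isotopy of $T^*\T$, with Hamiltonian zero near $0_\T$, whose lifted time-one map $\Psi$ satisfies
\[ \Psi(\phi^-_sz_0,t)=(\phi_sz_0,\,t+h(z_0,s))\qquad(z_0\in\Omega_0,\ 0\le s\le S). \]
Here $|h|\le C_0$, with $C_0$ independent of $S$.
\end{lemma}
\begin{proof}
Consider an orbit of either flow starting in $\Omega_0$. By \eqref{eq:strip} and Definition \ref{d:end}, $|\dot p|\le C\dot f$ along it. So a segment with both endpoints in $\Omega_0$ stays in $\{|p|\le Cc\}$, where the two flows agree. Therefore $\phi^-_sz_0\mapsto\phi_sz_0$ is well defined and injective on $\Omega$. For the same reason, the germ of $\phi_s\phi^-_{-s}$ at $z=\phi^-_sz_0$ depends only on $z$, and it is the identity if $z$ is close to $0_\T$. These germs glue to a symplectic embedding $\iota$ of a star-shaped neighborhood of $\Omega$. It is the identity near $\Omega_0$.

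The embeddings $\iota_\lambda(z)=\lambda^{-1}\iota(\lambda z)$, for $0<\lambda\le1$, equal the identity for small $\lambda$. The neighborhood retracts to $0_\T$, so this isotopy is generated by a Hamiltonian that vanishes near $\Omega_0$. Cut the Hamiltonian off outside a neighborhood of $\iota_\lambda(\Omega)$.

By continuity in $s$, $\Psi$ agrees at $\phi^-_sz_0$ with the lift of $\phi_s\phi^-_{-s}$. So $h$ is the integral of \eqref{eq:lift} along the $\phi$-orbit. The integrand vanishes on both ends. By \eqref{eq:strip}, the orbit spends a bounded time between them.
\end{proof}

Let $F\in Sh_{\La_-}$. Take the variation $t\mapsto\phi^-_{-t/c}F^\flat$ and tensor it with $\C_{[-cS,0)}$. Call the result $\cF\in Sh(\T\times\R)$, and put $\cG=\Psi\cF$.

The variation has $c\tau=g_-(\theta,\xi)$, and cutting it off adds non-negative multiples of $dt$ at both endpoints. So non-zero covectors of $SS(\cF)$ have $\tau>0$ and are of the form $(\phi^-_sz_0,-cs)$. Those of $SS(\cG)$ are of the form
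\begin{equation}\label{eq:SSG}
(\phi_sz_0,\,-cs+h(z_0,s)).
\end{equation}
In both cases $z_0\in\Omega_0$ and $0\le s\le S$, and $g(z_0)=c$ unless $s\in\{0,S\}$.

By \eqref{eq:strip} there is an $s_0$ such that $\phi_sz_0$ lies in the outer region whenever $g(z_0)=c$ and $s\ge s_0$. Put $C_1=C_0+cs_0$, choose $S$ with $cS>4C_1$, and set
\[ J=(-cS+C_1,-C_1),\qquad t_0=-cS/4,\qquad d=cS/2. \]
We read off three facts from \eqref{eq:SSG}.
\begin{itemize}
\item $\cG$ is supported over $[-cS-C_1,C_1]$.
\item Every point $(z,t)$ of $SS(\cG)$ has $g(z)\le c$.
\item If moreover $t\in J$, then $z$ lies in the outer region, $g(z)=c$ and $f(z)>0$.
\end{itemize}
Thus over $J$ the sheaf $\cG$ is a variation inside a positive set for $(f_+,g_+)$. We define
\[ \Phi(F)=\Wr_+(G_{t_0}). \]
By Lemma \ref{lm:var}(1), any other slice over $J$ gives the same functor.

\subsection{Fully-Faithfulness}
Let $F_1,F_2\in Sh_{\La_-}$, with associated sheaves $\cF_i$ and $\cG_i$. Note that $t_0\in J\cap(J+d)$.

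\begin{lemma}\label{lm:key}
Restriction to $t=t_0$, followed by $\Wr_+$, gives an isomorphism
\[ \Hom(\cG_1,\sT_d\cG_2)\simeq\Hom(\Phi F_1,\Phi F_2). \]
\end{lemma}
\begin{proof}
We first note that $\phi^-_s\La_-^\flat\cap\La_-^\flat=0_\T$ for $s\ge s_0$. Indeed, a common ray would give $z_0,z_0'\in\Omega_0$ at level $g=c$ with $\phi^-_sz_0=z_0'$. Then $\phi_sz_0=z_0'$ by the proof of Lemma \ref{lm:Psi}, which contradicts the choice of $s_0$. Since $d/c\ge s_0$, the microsupports of $\cF_1$ and $\sT_d\cF_2$ meet only in the zero section. The same then holds for $\cG_1$ and $\sT_d\cG_2$.

Let $\cH$ be the push-forward of $\uhom(\cG_1,\sT_d\cG_2)$ to $\R$. It has compact support in $J\cup(J+d)$. By \eqref{eq:hom}, its covectors are differences $\tau_2-\tau_1$, where
\[ (\theta,t;\xi,\tau_1)\in SS(\cG_1),\qquad(\theta,t;\xi,\tau_2)\in SS(\sT_d\cG_2). \]
We claim that $\tau_2\ge\tau_1$ for $t\in J$. If $\xi=0$, this holds because $\tau_1=0$. Otherwise put $z_i=(\theta,\xi/\tau_i)$. The point $z_1$ is in the outer region and has $g(z_1)=c$. If $\tau_2<\tau_1$, then $z_2$ lies further out on the same ray. Homogeneity gives $g(z_2)>c$, which is impossible. In the same way, $\tau_2\le\tau_1$ for $t\in J+d$.

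So $SS(\cH)$ has $\tau\ge0$ to the left of $t_0$, $\tau\le0$ to the right, and $\tau=0$ near $t_0$. The microlocal Morse lemma and non-characteristic restriction give
\[ \Gamma(\R,\cH)\simeq\cH_{t_0}\simeq\Hom(G_{1,t_0},G_{2,t_0-d}). \]

The rays of $SS(G_{1,t_0})$ pass through points $\phi_sz_0$ with $s\le S/4+C_0/c$. The rays in the forward flow of $SS(G_{2,t_0-d})$ pass through points $\phi_{s'}z_0'$ with $s'\ge3S/4-C_0/c$. All these points are in the outer region and have $g=c$. A common ray would therefore give $\phi_{s'-s}z_0'=z_0$ with $s'-s\ge s_0$, which is impossible. The rays also avoid $\La_+$, because $g_+>0$ on them. Lemma \ref{lm:wrap}(2) now gives
\[ \Hom(G_{1,t_0},G_{2,t_0-d})\simeq\Hom(\Wr_+G_{1,t_0},\Wr_+G_{2,t_0-d}).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The map induced by $\Phi$ is the composition
\[ \Hom(F_1,F_2)\to\Hom(\cF_1,\sT_d\cF_2)\simeq\Hom(\cG_1,\sT_d\cG_2)\simeq\Hom(\Phi F_1,\Phi F_2). \]
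The first arrow depends only on $(f_-,g_-)$, $c$ and $S$. Apply the same formula to the pair $(f_-,g_-)$ itself, viewed as an admissible pair from $\Sigma_-$ to $\Sigma_-$ with $\Psi=\mathrm{id}$. In that case $\Phi$ is the identity by Lemma \ref{lm:wrap}(1). So the first arrow is an isomorphism, and $\Phi$ is fully faithful in general.

Every step in the construction preserves colimits. It also preserves limits. Indeed, on a variation, tensoring with $\C_{[-cS,0)}$ equals $\uhom(\C_{(-cS,0]},-)$, and taking a slice is a shifted $!$-restriction. For $\Wr_+$ we use Lemma \ref{lm:wrap}(3).

If $F$ is a local system, then $\cF=F\boxtimes\C_{[-cS,0)}$. The Hamiltonian of $\Psi$ vanishes on its microsupport, so $\Phi F\simeq F$ naturally.

Now take a homotopy of pairs, possibly constant. Any two choices of $c$, $S$ and cut-offs at its endpoints are joined by a path of choices. Carry out the construction with this parameter. On the microsupport, the component of a covector along the parameter is bounded by $C(|\xi|+|\tau|)$. Near $t=t_0$ we also have $|\tau|\le C|\xi|$. So the slices $G_{t_0}$ form a variation that avoids $\La_+\setminus0_\T$, and Lemma \ref{lm:var}(1) identifies the two functors. Naturality under affine automorphisms follows by transporting the choices. Finally, the choices made for $\sigma$ are valid for each face.
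\end{proof}

\section{The Toric Hamiltonians}\label{s:ham}

A {\bf toric datum} is a tuple $(N,\sigma,\Sigma_\pm,\nu_\pm)$. Here $\nu_\pm$ is a strictly convex piecewise linear function on $\Sigma_\pm$, the function $\psi_-$ is concave, and $\psi_+\le\psi_-$. The last two conditions say that $K_{X_-}$ is nef over $U_\sigma$ and that $K_{X_+}\ge K_{X_-}$.

Let $A_\pm$ be the sets of generators, and $A=A_+\cup A_-$. Then $\psi_-\ge1$ on $A$. For $a\in A_\pm$ put $\nu_{\pm,a}=\nu_\pm(a)$. For $a\in A\setminus A_\pm$ put $\nu_{\pm,a}=\nu_\pm(a)+1$ and $p^\pm_a=0$.

Given complex functions $w=(w_a(p))_{a\in A}$, we set
\[ W=\sum w_ae^{i\theta_a},\qquad v=\sum w_ae^{i\theta_a}a,\qquad f=\operatorname{Re}W,\qquad g=-\operatorname{Im}W. \]
Then $\dot p=\operatorname{Re}v$ along $X_g$, and
\[ \cB(w):=X_gf=\operatorname{Re}\sum_{a,a'}\overline{w_a}\,(\partial_aw_{a'})\,e^{i(\theta_{a'}-\theta_a)}. \]
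This is linear in the differentiated factor. Suppose that $w$ and $w'$ are $O(|p|)$ with bounded derivatives, that $|w-w'|\le\epsilon|p|$, and that $0\le\chi\le1$ satisfies $|d\chi|\le C/|p|$. Then
\begin{equation}\label{eq:patch}
\cB(\chi w+(1-\chi)w')=\chi\cB(w)+(1-\chi)\cB(w')+O(\epsilon|p|).
\end{equation}

\subsection{Moment Coordinates}
For $h\in\R^A$ and $p\in\sigma$, let $r=r^h(p)$ minimize
\begin{equation}\label{eq:entropy}
\sum r_a(\log r_a-1+h_a)\qquad\text{subject to } r_a\ge0,\ \ \sum r_aa=p.
\end{equation}
This is the inverse of the toric moment map, and it is continuous on $\sigma$ \cite[\S4.2]{Fu}. In the relative interior of a face $\sigma'$, we have $r_a=e^{\langle\rho,a\rangle-h_a}$ for $a\in\sigma'$ and some $\rho\in M_\R$, and $r_a=0$ for the other $a$.

For $y=(y_+,y_-)\in\C^2$ put
\[ c_a(y)=\exp(-y_+\nu_{+,a}-y_-\nu_{-,a}),\qquad h_a=-\log|c_a|,\qquad w^y_a=\frac{c_a}{|c_a|}\,r^h_a . \]
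For $w=w^y$, the function $W$ over the interior of $\sigma'$ is the Laurent polynomial $\sum_{a\in\sigma'}c_ax^a$, where $x=e^{\rho+i\theta}$.

\begin{lemma}\label{lm:moment}
The following hold with constants independent of $h$, $y$ and $R\ge1$.
\begin{enumerate}
\item In the relative interior of $\sigma$ we have $|dr|\le C$, $|\partial r/\partial h|\le C|p|$, $|r_a\partial_ar_{a'}|\le Cr_{a'}$ and $\cB(w^y)\ge b|v|^2/|p|$.
\item If $y=(R,y_-)$ with $y_-\in[0,1]$, then $|r-p^+|\le C/R$ for $1\le|p|\le e$.
\item If $y=(0,R)$, then $|r-p^-|\le C|p|/R$ for $|p|\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Q=\sum r_a\,a\otimes a$. For $u\in\spn\sigma$ we have $\partial_ur_a=r_a\langle a,Q^{-1}u\rangle$. By the Cauchy--Binet formula, $\partial_ur$ is a convex combination of the coordinate vectors of $u$ in the bases contained in $A$. So it is bounded. The next two bounds follow from
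\[ \partial r_{a'}/\partial h_a=r_a\partial_ar_{a'}-\delta_{aa'}r_a,\qquad r_a\partial_ar_{a'}=r_{a'}\partial_{a'}r_a . \]
Finally $\cB(w^y)=\langle v,Q^{-1}\bar v\rangle$, and $\|Q\|\le C|p|$.

(2) Choose a maximal cone of $\Sigma_+$ containing $p$. Subtract a linear function so that $\nu_+$ vanishes on this cone. Then $\nu_{+,a}\ge b$ for each $a$ that is not one of its generators. Comparing the values of \eqref{eq:entropy} at $r$ and at $p^+$ gives $r_a\le C/R$ for these $a$. They determine the other entries of $r-p^+$ linearly.

(3) Divide $r$ and $p$ by $|p|$. This adds the term $\log|p|\cdot\sum r_a$ to \eqref{eq:entropy}. Concavity gives $\sum r_a\le\psi_-(\sum r_aa)$, with equality at $p^-$. Since $\log|p|\le0$, the new term is minimal at $p^-$. Now argue as in (2).
\end{proof}

The generators of a cone are linearly independent. Hence $|v|\ge b|p|$ in cases (2) and (3), once $R$ is large.

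Call a face $P$ of $\conv(A)$ a \emph{bottom face} if $\psi_-=1$ on $P$. Call $y$ \emph{nondegenerate} if, for every bottom face, $\sum_{a\in A\cap P}c_a(y)x^aa$ has no zero on the complex torus.

\begin{lemma}\label{lm:nondeg}
\leavevmode
\begin{enumerate}
\item The degenerate $y$ form a closed analytic subset of $\C^2$. It does not contain $(0,R)$ for large $R$.
\item For $y$ in a compact set of nondegenerate points, $|v|\ge b|p|$ for all small $p\in\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X_A$ be the closure of $\{[x^a]_{a\in A}\}$ in projective space. Its orbits correspond to the faces of $\conv(A)$.

(1) The orbits of the bottom faces form a closed subvariety of $X_A$. So degeneracy is a Zariski closed condition on $(c_a)$.

Now let $y=(0,R)$, let $P$ be a bottom face, and let $r=(|c_ax^a|)_{a\in A\cap P}$. This vector minimizes \eqref{eq:entropy} among vectors supported on $P$, for $p=\sum r_aa$. We may rescale so that $|p|=1$, since $\sum r_a=\psi_-(p)$ for all these vectors. The same equality shows that $p^-$ is supported on $P$. As before we get $|r-p^-|\le C/R$, so the sum does not vanish.

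(2) Suppose not. Then there are sequences $y_k\to y$ and $(\theta_k,p_k)$, with $p_k\to0$ in the relative interior of $\sigma$ and $v_k/|p_k|\to0$. We may assume that $[x_k^a]$ converges to a point in the orbit of a face $P$. It suffices to show that $P$ is a bottom face.

We have $\langle\rho_k,a\rangle\le\log|p_k|+O(1)$ for all $a\in A$, with equality for $a\in P$. Let $q$ be the barycenter of $A\cap P$. Expanding $q$ in the generators of $\Sigma_-$ gives
\[ \log|p_k|+O(1)=\langle\rho_k,q\rangle\le\psi_-(q)\log|p_k|+O(1). \]
Hence $\psi_-(q)\le1$. Since $\psi_-$ is concave and at least $1$ on $P$, it equals $1$ on $P$.
\end{proof}

\subsection{Smoothing}
\begin{lemma}\label{lm:smooth}
For small $\eta>0$ there are smooth functions $\tilde r^h_a$ and $\tilde p^\pm_a$ on $N_\R\setminus0$, with $\tilde r^h$ smooth in $h$ and $\tilde p^\pm$ homogeneous, that have the following properties on $\sigma$.
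\begin{enumerate}
\item $0\le\tilde r_a\le r_a\le\tilde r_a+C\eta|p|$, and the derivatives of $\tilde r$ along $\spn\sigma$ are bounded by $C$. The same holds for $\tilde p^\pm$. Also $|\partial\tilde r/\partial h|\le C|p|$.
\item Define $\tilde w^y$ using $\tilde r$ in place of $r$, and let $v$ be computed from $w^y$. Then
\[ \cB(\tilde w^y)\ge b|v|^2/|p|-C\eta|p|,\qquad\cB(\tilde p^\pm)\ge\psi_\pm-C\eta|p|. \]
\item $w=\tilde p^\pm$ defines a $\Sigma_\pm$-end.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\vartheta$ be a smooth convex function that vanishes on $(-\infty,1]$ and has slope $1$ on $[2,\infty)$. Let $\mu$ be a smooth probability density with compact support in the relative interior of $\sigma$. Put
\[ \tilde r_a(p)=\eta|p|\int\vartheta\Big(\frac{r_a(p')}{\eta|p|}\Big)d\mu(u),\qquad p'=p+\eta^2|p|u, \]
and define $\tilde p^\pm$ in the same way. These functions are smooth on a conic neighborhood of $\sigma\setminus0$ in $\spn\sigma$. Extend them by a linear projection and a conic cut-off.

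Write $\vartheta'_a=\vartheta'(r_a(p')/\eta|p|)$. Since $\vartheta(x)-x\vartheta'(x)$ is bounded,
\begin{equation}\label{eq:der}
\partial_a\tilde r_{a'}(p)=\int\vartheta'_{a'}\,\partial_ar_{a'}(p')\,d\mu+O(\eta).
\end{equation}
Convexity gives $\vartheta(x)\le(x-1)\vartheta'(x)$, and $|r_a(p')-r_a(p)|\le C\eta^2|p|$. Therefore
\begin{equation}\label{eq:ea}
\tilde r_a\le e_ar_a,\qquad\text{where } e_a=\textstyle\int\vartheta'_a\,d\mu\in[0,1].
\end{equation}
This gives (1).

Where $\vartheta'_{a'}\ne1$, Lemma \ref{lm:moment} gives $|r_a\partial_ar_{a'}|\le C\eta|p|$ at $p'$. So $\cB(\tilde w^y)(p)=\int\cB(w^y)(p')\,d\mu+O(\eta|p|)$. The same argument applies to $p^\pm$, because $p_a\partial_ap_{a'}=\delta_{aa'}p_a$ almost everywhere. This gives (2).

For (3) we drop the sign $\pm$. The only condition that does not follow from (1) and (2) is the bound on $X_gD$. Take $|p|=1$, and sum over the generators of the smallest cone containing $p$:
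\[ X_gD=\sum_a\tilde p_a\cos\theta_a(1-\cos\theta_a)-\sum_{a,a'}p_a(\partial_a\tilde p_{a'})\sin\theta_a\sin\theta_{a'} . \]
We claim that
\[ |p_a\partial_a\tilde p_{a'}-\delta_{aa'}e_ap_a|\le C\sqrt{\eta\,p_ap_{a'}}. \]
If $p_{a'}<\eta/2$, the left side is zero. So let $p_{a'}\ge\eta/2$. If $p_a\le C\eta^2$, the left side is at most $Cp_a$, which suffices. If $p_a>C\eta^2$, then $p_a(p')>0$ for every $p'$, so $\partial_ap_{a'}(p')=\delta_{aa'}$. By \eqref{eq:der} the left side is then at most $C\eta p_a$, which suffices again.

Now use $\cos\theta(1-\cos\theta)\le\sin^2\theta\le2(1-\cos\theta)$ and \eqref{eq:ea}. We get
\[ X_gD\le C\sqrt\eta\sum p_a\sin^2\theta_a\le C\sqrt\eta\,D.\qedhere \]
\end{proof}

\subsection{A Uniform Choice of Admissible Pairs}
We consider four operations on toric data of rank $n$: applying a lattice isomorphism, adding linear functions to $\nu_\pm$, passing to a face, and \emph{completing}. To complete a datum, write $U_\sigma=U'\times(\C^*)^k$, where $U'$ has a fixed point, and replace the factor $(\C^*)^k$ by $\C^k$.

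Let $\cS$ be the class generated under these operations by finitely many data. It is finite up to the first two operations.

\begin{proposition}\label{pp:pairs}
One can assign to each datum in $\cS$ a homotopy class of admissible pairs, compatibly with the first three operations. Each class has a representative that depends on $\theta$ only through the $e^{i\theta_a}$, $a\in A$.
\end{proposition}
\begin{proof}
Choose $R$ large, and choose a smooth path $\gamma:[0,1]\to\C^2$, constant near its endpoints, with
\[ \gamma(0)=(R,y_-),\quad y_-\in[0,1],\qquad\gamma(1)=(0,R). \]
We require $\gamma$ to be nondegenerate for every datum in $\cS$. This is possible by Lemma \ref{lm:nondeg}(1). Indeed, the complement of finitely many proper analytic subsets is connected and meets $\R^2$ in a dense set. We use this one path for all data.

Let $\ell=\log|p|$ and let $L$ be large. Define $w$ as follows:
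\[
\begin{array}{ll}
\ell\ge1: & \tilde p^+,\\
0\le\ell\le1: & \text{a convex interpolation of $\tilde p^+$ and $\tilde w^{\gamma(0)}$},\\
-L\le\ell\le0: & \tilde w^{\gamma(0)},\\
-2L\le\ell\le-L: & \tilde w^{\gamma(-1-\ell/L)},\\
-2L-1\le\ell\le-2L:\quad & \text{a convex interpolation of $\tilde w^{\gamma(1)}$ and $\tilde p^-$},\\
\ell\le-2L-1: & \tilde p^-.
\end{array}
\]
In the two interpolation zones $\cB(w)\ge b|p|$, by Lemma \ref{lm:moment}, Lemma \ref{lm:smooth} and \eqref{eq:patch} with $\epsilon=C(1/R+\eta)$. In the fourth zone, the variation of $\gamma$ changes $\cB$ by $O(|p|/L)$. So for large $L$, Lemma \ref{lm:nondeg}(2) gives $\cB(w)\ge b|p|$ there too.

In the third zone $v$ may vanish. It does so exactly at the critical points of the Laurent polynomials $\sum_{a\in\sigma'}c_ax^a$. These have finitely many critical values. Symmetry may force some of those values to be zero, so we shift $g$. Let $\chi(\ell)$ be a cut-off equal to $1$ on $[-L,0]$ and supported in $(-L-1,1)$. Set
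\[ f=\operatorname{Re}W,\qquad g=-\operatorname{Im}W+\kappa\chi . \]
Take $\kappa>0$ smaller than every positive imaginary part of a critical value. Take it also small enough that $X_gf>0$ persists outside the third zone. Before smoothing, $v$ has no zero on the compact part of $\{g=0\}$ in the third zone. By Lemma \ref{lm:smooth}(2), for small $\eta$ we get $X_gf>0$ on $\{g=0\}$ in that zone. The tangency condition holds since $w_a=0$ on faces not containing $a$. So $(f,g)$ is admissible.

We now check that the other choices do not affect the class. Admissibility involves only the restriction to $Y^\circ$, so the extension off $\sigma$ is irrelevant. Two choices of $L$, $\kappa$, $\eta$ and cut-offs are joined by a path of choices, after increasing $L$ and then decreasing $\kappa$ and $\eta$. Two smoothings with the properties in Lemma \ref{lm:smooth} are joined by a line segment. Here we use \eqref{eq:patch}, and the fact that $X_gD$ is linear in $g$.

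For the norm on $\spn\sigma$, we allow the quotient inner product of $\R^A$, the restrictions of these from data having $\sigma$ as a face, and convex combinations. This is a compact connected set of choices, so one $R$ serves for all of them.

Compatibility with isomorphisms is now clear. Compatibility with faces holds because $r^h$ and $p^\pm$ restrict to the corresponding functions of the face. Adding linear functions to $\nu_\pm$ does not change $r^h$ or nondegeneracy, and scaling these functions to zero gives a homotopy.
\end{proof}

\section{Rigidity of the Local Functors}\label{s:rigid}

A functor is \emph{$U$-linear} if it is a colimit-preserving functor of $\QCoh(U)$-modules. Such a functor is given by a kernel on the derived fiber product over $U$. We call it \emph{coherent} if the kernel is a bounded coherent complex.

A coherent functor between the $X_\pm$ preserves $\Coh$ and has a linear right adjoint. So the properties of being fully faithful and of being an equivalence are stable under base change, and can be checked \'etale locally.

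\begin{lemma}\label{lm:HH}
Let $X_+\to U\leftarrow X_-$ be locally toric, with $U$ affine. Let $\Phi:\QCoh(X_-)\to\QCoh(X_+)$ be fully faithful and colimit-preserving. Then $\End(\Phi)$ has no negative cohomology, and $H^0=\C[U]$. If $\Phi$ is $U$-linear, the same holds for $U$-linear endomorphisms, and these also have $H^1=0$.
\end{lemma}
\begin{proof}
By fully-faithfulness we may replace $\Phi$ by the identity of $X=X_-$. Its endomorphisms are $\Hom(\Delta^*\Delta_*\cO,\cO)$, for the absolute or the derived relative diagonal. The complex $\Delta^*\Delta_*\cO$ lives in degrees $\le0$. Its $H^0$ is the sum of $\cO$ and the structure sheaves of the twisted sectors, and the latter are torsion. This proves the statements in degrees $\le0$.

In the relative case all lower cohomology sheaves are torsion as well, so they do not contribute to $H^1$. We have $H^1(X,\cO)=0$, since $U$ has rational singularities. A twisted sector can contribute to $H^1$ only if it has codimension one, and then it contributes the sections of its normal bundle. There are none, because the stabilizer acts non-trivially on that bundle.
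\end{proof}

\subsection{The Functor of a Toric Datum}
Fix $\cS$ and the classes of Proposition \ref{pp:pairs}. By Theorem \ref{thm:A} and \eqref{eq:ccc}, each datum has a fully faithful functor $\Phi_\sigma:\QCoh(X_{\Sigma_-})\to\QCoh(X_{\Sigma_+})$.

\begin{proposition}\label{pp:local}
$\Phi_\sigma$ is $U_\sigma$-linear and coherent. Up to linear isomorphism, it is compatible with the first two operations and restricts to $\Phi_{\sigma'}$ over each face. Over the open torus it is the identity. If $\psi_+=\psi_-$ is a linear function, then $\Phi_\sigma$ is an equivalence.
\end{proposition}
\begin{proof}
Write $\Phi=\Phi_\sigma$, $U=U_\sigma$ and $X_\pm=X_{\Sigma_\pm}$. The source and the target give two maps $\C[U]\to H^0\End(\Phi)=\C[U]$. They agree, because $\Phi$ is the identity on sheaves pushed forward from the open torus, and $\C[U]$ acts faithfully on those.

A linear structure on $\Phi$ is a map $\C[U]\to\End(\Phi)$ of algebras over $\C[U]\otimes\C[U]$. Since $\End(\Phi)$ has no negative cohomology, this is the same as a map to $H^0\End(\Phi)$. So a linear structure exists and is unique. The compatibilities now follow from Theorem \ref{thm:A} and the properties of \eqref{eq:ccc}.

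Since $\Phi$ preserves limits and colimits, it has a left adjoint that preserves compact objects. The kernel of this adjoint on $X_+\times X_-$ is perfect, because the diagonal of $X_+$ is perfect. It is supported on the fiber product, which is proper over both factors. By Grothendieck duality, the kernel of $\Phi$ is bounded coherent too.

Suppose that $\psi_\pm=m$ is linear. Translation by $2\pi m$ fixes each $e^{i\theta_a}$, so it commutes with $\Phi$. Thus the image of $\Coh(X_-)$ is an admissible subcategory stable under $\otimes\,\omega$. By Serre duality over $U$, it is orthogonal to its complement in both directions. Projection onto it is then an idempotent endomorphism of the identity functor. Since $\C[U]$ is a domain, the complement is zero.
\end{proof}

\subsection{Independence of the Chart}
\begin{lemma}\label{lm:rigid}
Consider a locally toric diagram over $\cU$. Let $u$ be a function on $\cU$ such that the diagram over $\cU_0=\{u=0\}$ is again locally toric, of dimension one less. Let $\Phi$ and $\Phi'$ be coherent fully faithful $\cU$-linear functors. If their restrictions to $\cU_0$ are isomorphic near a point $x$, then $\Phi\simeq\Phi'$ on a Zariski neighborhood of $x$ in $\cU$.
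\end{lemma}
\begin{proof}
Shrink $\cU$ to be affine. The complex $\cH$ of linear maps from $\Phi$ to $\Phi'$ has finitely generated cohomology. The module $H^1(\cH)/uH^1(\cH)$ embeds in $H^1(\cH|_{\cU_0})$, which vanishes by Lemma \ref{lm:HH}. By Nakayama's lemma, $H^1(\cH)=0$ near $x$. Hence the given isomorphism lifts to a map of kernels. The support of its cone has closed image in $\cU$, and this image misses $x$.
\end{proof}

\begin{lemma}\label{lm:group}
Let a product $\Gamma$ of copies of $\mathbb G_m$ and $\mathbb G_a$ act on the diagram of a datum in $\cS$. For every $k\in\Gamma$, the functors $k^*\Phi_\sigma$ and $\Phi_\sigma$ are Zariski locally isomorphic.
\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is one-dimensional. By Lemma \ref{lm:rigid}, the two pull-backs of $\Phi_\sigma$ to $U_\sigma\times\Gamma$ are locally isomorphic on an open set $O\supset U_\sigma\times\{1\}$. Given $x$ and $k$, a general $k_1\in\Gamma$ satisfies both $(x,k_1)\in O$ and $(kx,k_1k^{-1})\in O$. Compose the two resulting isomorphisms of germs.
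\end{proof}

Let $\alpha:U\to U_\sigma$ be a chart together with a datum in $\cS$. We call it \emph{polarized} if $\nu_\pm$ are rational and the toric $\Q$-line bundles that they define have the same degrees as $\mathcal L_\pm$ on all curves contracted over $U$.

\begin{proposition}\label{pp:chart}
Let $\alpha:U\to U_\sigma$ and $\alpha':U\to U_{\sigma'}$ be polarized charts. Then $\alpha^*\Phi_\sigma$ and $\alpha'^*\Phi_{\sigma'}$ are isomorphic near every closed point $x\in U$.
\end{proposition}
\begin{proof}
{\bf Step 1: centering.} Pass to the face whose orbit contains $\alpha(x)$, complete the datum, and translate in the factor $\C^k$. By Proposition \ref{pp:local} and Lemma \ref{lm:group}, this does not change the germ of $\alpha^*\Phi_\sigma$. Do the same for $\alpha'$. After shrinking $U$, we may assume that both cones have dimension $n$ and that $\alpha^{-1}(0)=\alpha'^{-1}(0)=\{x\}$.

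{\bf Step 2: graded charts.} Suppose that $\alpha$ and $\alpha'$ are isomorphisms, and that they identify the gradings given by interior lattice points of $\sigma$ and $\sigma'$. The two tori $T$ and $T'$ are then maximal tori in the linear algebraic group of graded automorphisms of $U$. The subgroup that they generate is closed and connected. So they are conjugate by a finite product of elements of $T$ and $T'$.

Elements of $T$ and $T'$ act on the diagram, fix $x$, and preserve the numerical classes of the polarizations. By Lemma \ref{lm:group} they preserve the germs of both functors. We may therefore assume that $T=T'$ and that the base points of the open orbit agree. Then $\alpha'\alpha^{-1}$ comes from a lattice isomorphism. It matches the stacky fans, and it matches the $\nu_\pm$ up to linear functions. Proposition \ref{pp:local} applies.

{\bf Step 3: degeneration to graded charts.} Choose a prime divisor over $x$ on the normalized blow-up of $x$. This blow-up is toric in both charts. So the valuation of the divisor is monomial in both, given by interior lattice points $\lambda\in\sigma$ and $\lambda'\in\sigma'$. Let $I_k$ be its valuation ideals, and put
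\[ \cU=\operatorname{Spec}_U\bigoplus_{k\in\Z}I_ku^{-k}. \]
Over $u\ne0$ this is $U\times\C^*$. The maps $\lambda(u)^{-1}\alpha$ and $\lambda'(u)^{-1}\alpha'$ extend to \'etale maps
\[ \beta:\cU\to U_\sigma\times\C,\qquad\beta':\cU\to U_{\sigma'}\times\C, \]
and these are graded isomorphisms on the fiber $\cU_0$. Pulling back the toric diagrams gives two diagrams over $\cU$, which agree over $u\ne0$.

We claim that they agree everywhere. Fix a sign, and let $\bar X$ and $\bar X'$ be the two coarse spaces. They are $\Q$-factorial. They are isomorphic in codimension one, because their central fibers are irreducible and birational to $\cU_0$.

Transport the polarization of $\bar X'$ to $\bar X$. Along the section $\{x\}\times\C$ the fibers of $\bar X$ form a constant family. For $u\ne0$ the transported class agrees on these fibers with the polarization of $\bar X$, so it agrees at $u=0$ too. Hence it is relatively ample near $(x,0)$, and $\bar X\simeq\bar X'$ there. The $\C^*$-action on $\cU$ extends this isomorphism over all of $\cU_0$. It lifts to the orbifolds, since a smooth orbifold is determined by its coarse space and its ramification indices along divisors \cite{GeS}. This proves the claim, and shows that the polarizations match on $\cU_0$.

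By Step 2, the functors $\beta^*\Phi_\sigma$ and $\beta'^*\Phi_{\sigma'}$ are isomorphic on $\cU_0$ near $(x,0)$. By Lemma \ref{lm:rigid}, they are isomorphic near $(x,u_0)$ for some $u_0\ne0$. Restrict to $u=u_0$, and remove $\lambda(u_0)$ and $\lambda'(u_0)$ by Lemma \ref{lm:group}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

\subsection{Gluing}
We first find polarized charts. Take a chart near a closed point $x$, with $\alpha(x)$ in the closed orbit. Let $\pi$ be either of the two morphisms. The toric fiber over $\alpha(x)$ is a deformation retract of $X_\Sigma$, up to a torus factor. Its $H^2(-,\Q)$ is the space of rational piecewise linear functions modulo linear ones \cite{HS}. So at $x$, the section $c_1(\mathcal L_\pm)$ of $R^2\pi_*\Q$ agrees with the class of some $\nu_\pm$. This function is strictly convex, since $\mathcal L_\pm$ is ample on the fiber. The sheaf $R^2\pi_*\Q$ is constructible, so the two sections agree on a Zariski neighborhood of $x$.

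The hypotheses on $K_{X_\pm}$ say that $(N,\sigma,\Sigma_\pm,\nu_\pm)$ is a toric datum. Cover $Z$ by finitely many such charts $\alpha_i:U_i\to U_{\sigma_i}$, and let $\cS$ be generated by their data. We obtain coherent fully faithful functors $\Phi_i=\alpha_i^*\Phi_{\sigma_i}$. By Proposition \ref{pp:chart}, they are locally isomorphic on each $U_i\times_ZU_j$.

By Lemma \ref{lm:HH}, these local isomorphisms are unique up to units on the base. The perfect complex $\Phi_i(\cO)$ has rank one. So units act trivially on the normalized functor
\[ \widehat\Phi_i=\Phi_i\otimes(\det\Phi_i(\cO))^{-1}. \]
The induced local isomorphisms $\widehat\Phi_i\simeq\widehat\Phi_j$ are therefore independent of all choices. They glue on double overlaps and satisfy the cocycle condition on triple overlaps. There are no higher compatibilities to check, since $\End(\widehat\Phi_i)$ has no negative cohomology. By \'etale descent, the kernels glue to a bounded coherent kernel on the derived fiber product $X_-\times_ZX_+$. The resulting functor is fully faithful, because it is so locally.

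Suppose finally that $K_{X_+}=K_{X_-}$. Then $X_\pm$ map to their common relative canonical model $Z'$. In a chart, $Z'$ is given by the maximal cones on which $\psi_+=\psi_-$ is linear. The diagram $X_+\to Z'\leftarrow X_-$ is locally toric, and $\psi_\pm$ is linear in each of its charts. Apply the construction over $Z'$. By Proposition \ref{pp:local}, the functor is locally an equivalence, hence an equivalence. \qed

\subsection{Proof of Corollary \ref{cor:main}}
Let $Z$ be $\Q$-Gorenstein with toric singularities. Let $X\to Z$ be a projective birational map from a smooth orbifold, with $K_X\le K_Z$. This covers every resolution in the corollary; for (2), use the negativity lemma. By Theorem \ref{thm:main}, it suffices to show that $X$ is toric in any given chart of $Z$, after shrinking the chart around a point.

The inequality shows that $X$ is unramified along non-exceptional divisors, and that every exceptional divisor $E$ has log discrepancy at most $1$ over $Z$. So the center of $E$ lies in the singular locus, hence in the toric boundary $\partial$. The divisor $K_Z+\partial$ is Cartier and the pair is log canonical. The log discrepancy of $E$ for this pair is thus an integer in $[0,1)$. Hence $E$ is a log canonical place, and so it is a toric divisor.

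Let $X'$ be a projective simplicial toric model that extracts exactly these divisors. It is isomorphic in codimension one to the coarse space $\bar X$ of $X$. Let $H$ be the strict transform on $X'$ of a relatively ample divisor on $\bar X$. As above, $H$ is locally numerically equivalent to a toric $\Q$-divisor. Since $Z$ has rational singularities, the two are locally $\Q$-linearly equivalent \cite[12.1.4]{KM}. Now $\bar X$ is the relative Proj of the section algebra of $H$, so it is toric. It is simplicial because it has quotient singularities. The ramification of $X$ lies on toric divisors, so $X$ is a toric orbifold by \cite{GeS}. \qed

\end{document}
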